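\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{alg}{Algorithm}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}
\begin{center}
{\Large\bf Convergence of the CART Algorithm at an Algebraic Rate}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that CART regression trees converge in mean square at an algebraic rate $n^{-c}$ for every bounded regression function of positive fractional smoothness. The responses are assumed to be noisy, and the design density to be bounded above and below and of positive smoothness. The greedy splitting rule is not modified, and the tree is either stopped at a minimal leaf size or fully grown and pruned. Algebraic rates were previously known under impurity decrease conditions, while the general rate for additive models was logarithmic. The proof has parallels with a convergence argument for adaptive finite elements with maximum marking. We also show that in dimension $d\geq7$ no pruning rule attains the minimax exponent.
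\end{abstract}

\section{Introduction}

Regression trees are among the most widely used tools for prediction, both on their own and as building blocks of bagging, random forests and boosting. Most of them are grown by the CART rule of Breiman, Friedman, Olshen and Stone \cite{bfos}, which cuts each cell by the coordinate hyperplane that lowers the residual sum of squares the most.

How fast these trees converge has remained unclear, for two reasons. First, a cut sees only one-dimensional marginals. For the function $(x_1-\frac12)(x_2-\frac12)$ and a uniform design, no cut of the unit square reduces the population variance at all. Second, when the signal is weak the rule tends to cut very thin slices off a cell. This end-cut preference \cite{bfos} is known to spoil pointwise rates \cite{ckt}.

The consistency theorem in \cite{bfos} assumes that the cells shrink and does not derive this from the splitting rule. Scornet, Biau and Vert \cite{sbv} removed the assumption for additive regression functions. For additive functions of bounded variation, Klusowski and Tian \cite{kt} obtained the rate $1/\log n$. Algebraic rates were proved in \cite{chi,mw} under the sufficient impurity decrease condition, which requires that in every box some cut removes a fixed fraction of the variance; see \cite{blum} for a probabilistic version. Other results change the algorithm, for instance by balanced and randomized splits \cite{wa} or by a grid \cite{zheng}. For irregular distributions, greedy trees and forests can fail altogether \cite{bdl}. To our knowledge, no algebraic rate is available for CART itself on a H\"older class, even for additive functions.

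In this work we prove that
\begin{equation}\label{rate}
\E\big(\hat m(X)-m(X)\big)^2\leq Cn^{-c}
\end{equation}
for some $c>0$, with no structural condition on the regression function $m$ (Theorems \ref{thm_leaf} and \ref{thm_prune}). All H\"older functions and all bounded functions of bounded variation are covered. Unlike \cite{chi,kt}, we keep the dimension fixed and need the noise to be nondegenerate.

Our starting point is that CART runs the loop of an adaptive finite element method,
\[
\textsf{SOLVE}\to\textsf{ESTIMATE}\to\textsf{MARK}\to\textsf{REFINE},
\]
with the maximum strategy. Impurity decrease conditions correspond to proofs by error contraction. Our proof instead has parallels with the argument by which Xu and Zou \cite{xz}, extending \cite{msv,siebert}, proved convergence for an inverse problem without any contraction. They compare the algorithm with a limiting problem, and separate the region where the mesh size vanishes from the region that is never refined. The marked indicator belongs to the first region and is therefore small. The maximum strategy passes this smallness on to the second region. Three differences have to be dealt with here.
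\begin{itemize}
\item The marked indicator is a maximum of many noisy quantities, and it is not bounded even when the mesh size is small. We bound it at the moments when the tree cuts off a hyperplane near which the noise is unusually quiet. These hyperplanes are constructed like Kahane's slow points of Brownian motion \cite{kahane}.
\item The indicator is not reliable, since it can be small while the error is large. We use the noise to bound it from below. A loose analogue of the limiting problem is an auxiliary tree in which a given interval is never cut. This tree does not see how the observations are arranged inside the interval.
\item Bisection reduces the mesh size by a fixed factor, whereas one CART cut can skip many scales. For an algebraic rate we must show that long jumps use up only a small fraction of the $\log n$ available scales.
\end{itemize}

The proof accordingly has three steps. We show that an interval cannot stay uncut through many nodes with a bounded marked indicator. We then use this to control the jumps. Finally, we find of the order of $\log n$ such nodes on a typical path and conclude that every side is halved of the order of $\log n$ times.

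Section 2 describes the model and section 3 the algorithm. The auxiliary tree is studied in section 4. Section 5 contains the convergence rates and a lower bound, and some remarks close the paper.

Throughout, $\Omega=(0,1]^d$, $L=\log_2n$, and $n$ is sufficiently large. A box $B$ is a product of half-open intervals. Its $s$-th side has length $h_s(B)$, the product of its other sides is $Q_s(B)$, and $v(B)=n|B|$. The positive constants $c$ and $C$ may change from line to line. They depend only on $d$, the quantities $K,\alpha,\nu$ below and the parameters fixed in each statement. \emph{With high probability} means with probability at least $1-Cn^{-c}$.

\section{Mathematical formulations}

Let $(X_i,Y_i)$, $1\leq i\leq n$, be independent copies of $(X,Y)\in\Omega\times\mathbb R$. Let $p$ be the density of $X$ and $m(x)=\E[Y|X=x]$, both extended by zero outside $\Omega$. We assume the following for some $K\geq1$ and $\alpha\in(0,1]$.
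\begin{itemize}
\item[(A1)] $p\leq K$ and $\E[e^{|Y|}|X]\leq K$.
\item[(A2)] The law of $(X,Y)$ is at least $K^{-1}dx\otimes\nu$ on $\Omega\times\mathbb R$, where $\nu$ is a probability measure that is not a point mass.
\item[(A3)] $\|m(\cdot+y)-m\|_{L^1}+\|p(\cdot+y)-p\|_{L^1}\leq K|y|^\alpha$ for all $y\in\mathbb R^d$.
\end{itemize}
In particular $|m|\leq K$ and $p\geq1/K$ on $\Omega$. If $p$ is bounded above and below, (A1) and (A2) hold for bounded $m$ with Gaussian noise, and for binary responses with probabilities bounded away from $0$ and $1$.

We use (A2) through the usual splitting construction \cite{nummelin}. Each observation is labelled \emph{neutral} with probability $1/K$, and a neutral observation has law $dx\otimes\nu$. Fix $y_-<y_+$ with $\nu(-\infty,y_-]>0$ and $\nu[y_+,\infty)>0$. Let $N(B)$ be the number of observations in a box $B$, and let $N^-(B)$ and $N^+(B)$ count the neutral ones with $Y_i\leq y_-$ and $Y_i\geq y_+$ respectively. We write $\bar Y_B$ for the mean response in $B$, and put $\mu_B=\E[Y|X\in B]$ and
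\[
R(B)=n\int_B(m-\bar Y_B)^2p,\qquad
\hat R(B)=\sum_{X_i\in B}\big[(Y_i-\bar Y_B)^2-(Y_i-m(X_i))^2\big].
\]
The following estimates are of a standard type \cite{gkkw}.

\begin{lem}\label{lem_event}
There are a constant $\kappa\geq1$ and an event $\mathcal E$ of probability at least $1-2/n$ on which every box $B\subset\Omega$ satisfies
\begin{align}
\kappa^{-1}v(B)\leq N^\pm(B)\leq N(B)&\leq\kappa v(B)&&\text{if }v(B)\geq L^2,\label{counts}\\
(N(B)+v(B))(\bar Y_B-\mu_B)^2&\leq CL^3&&\text{if }N(B)\geq1,\label{means}\\
|\hat R(B)-R(B)|&\leq\tfrac12R(B)+CL^3&&\text{if }N(B)\geq1.\label{risks}
\end{align}
\end{lem}

\begin{proof}
Let $f$ be the constant $1$, the positive or negative part of $Y$, or one of the indicators counted by $N^\pm$. Bernstein's inequality and a union bound give, with probability at least $1-1/n$,
\begin{equation}\label{bern}
\Big|\sum_{X_i\in B}f_i-n\E[f\,1_B(X)]\Big|\leq C\big(\sqrt{Lv(B)}+L\big)
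\end{equation}
for all boxes with vertices in $n^{-1}\mathbb Z^d$. Any box lies between two such boxes whose values of $v$ differ by at most $2d$. Since $f\geq0$, \eqref{bern} extends to all boxes, and \eqref{counts} follows.

Let $C_1$ be a large constant. If $v(B)\leq C_1L$, then $\sum_{X_i\in B}(1+|Y_i|)\leq CL$, which gives \eqref{means} and \eqref{risks}. Otherwise \eqref{bern} yields $N(B)\leq Cv(B)$ and $|\bar Y_B-\mu_B|\leq C\sqrt{L/v(B)}\leq1$, hence \eqref{means}. For $|\mu|\leq K+1$, the variable $f_\mu=(Y-\mu)^2-(Y-m(X))^2$ satisfies
\[
\E[f_\mu|X]=(m(X)-\mu)^2,\qquad \E[|f_\mu|^r|X]\leq r!\,C^r(m(X)-\mu)^2\quad(r\geq2).
\]
By Bernstein's inequality, with probability at least $1-1/n$ its sum over $B$ differs from the expected sum by at most half of the latter plus $CL$, for all grid boxes and all such $\mu\in n^{-1}\mathbb Z$. By \eqref{bern}, rounding $B$ and $\mu$ to the grid changes both sums by at most $CL$. Taking $\mu=\bar Y_B$ gives \eqref{risks}.
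\end{proof}

From now on $H$ is a fixed power of two with $H\geq16\kappa^2$.

\section{Split indicators and the adaptive algorithm}

Almost surely the observations have distinct coordinates. A \emph{cut} of a box $A$ in direction $s$ is made at the midpoint between two consecutive values of $\{X_{is}:X_i\in A\}$. The closed interval between these values is its \emph{gap}. Given $k\geq1$, the cut is \emph{admissible} if both children $A'$ and $A''$ contain at least $k$ observations. Its indicator is
\begin{equation}\label{ind}
\Big(\frac{N(A')N(A'')}{N(A)}\Big)^{1/2}|\bar Y_{A'}-\bar Y_{A''}|
=\Big(\frac{N(A')N(A)}{N(A'')}\Big)^{1/2}|\bar Y_{A'}-\bar Y_A|.
\end{equation}
The square of \eqref{ind} is the decrease in the residual sum of squares.

\begin{alg}[CART]\label{alg}
Start from $A=\Omega$.
\begin{enumerate}
\item \emph{\textsf{(SOLVE)}} Compute $\bar Y_A$. If $N(A)<2k$, declare $A$ a leaf and stop.
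\item \emph{\textsf{(ESTIMATE)}} Compute the indicators of all admissible cuts of $A$.
\item \emph{\textsf{(MARK)}} Mark a cut with the largest indicator $\eta(A)$. Break ties by the smallest direction and then the smallest position.
\item \emph{\textsf{(REFINE)}} Perform this cut and apply the same steps to both children.
\end{enumerate}
\end{alg}

We identify a subtree containing the root with its set $\mathcal S$ of leaves. The estimator $\hat m_{\mathcal S}$ equals $\bar Y_B$ on each $B\in\mathcal S$.

The nodes containing a point $x\in\Omega$ form its \emph{path}. A face is denoted by $\sigma=(s,\pm)$ and the opposite face by $-\sigma$. For a box $A\ni x$, the distance from $x$ to the face $\sigma$ of $A$ is $a_\sigma(A)$.

\section{An auxiliary tree}

In this section we show that an interval does not survive many nodes with a bounded marked indicator. Fix $x\in\Omega$, a face $\sigma=(s,\pm)$ and $\Lambda\geq1$. Let $U_j$ be the interval of points on the side $\sigma$ of $x_s$ at a distance between $2^{-j}$ and $2^{1-j}$ from it.

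A \emph{window} is an interval of integers $\omega=[j_0,j_1]\subset[2,L]$. A \emph{test} for $\omega$ is a pair $(A,j)$, with $A$ on the path of $x$ and $j\in\omega$, such that $\eta(A)\leq\Lambda$ and
\begin{equation}\label{test}
a_\sigma(A)\geq2^{2-j_0},\qquad a_{-\sigma}(A)\leq2^{3-j},\qquad
n|Q_s(A)|\min\{a_{-\sigma}(A),2^{-j}\}\geq kL^2.
\end{equation}
Its box is $F=Q_s(A)\times U_j$. A family of tests is \emph{separated} if the volumes of any two of their boxes differ by a factor of at least $H$. Let $G_\sigma(\omega)$ be the largest size of such a family.

\begin{lem}\label{lem_test}
There is $q>0$, depending on $\Lambda$, such that for any family of disjoint windows and any integers $r_\omega\geq0$,
\[
\PP\big(\mathcal E\cap\{G_\sigma(\omega)\geq r_\omega\text{ for all }\omega\}\big)\leq2^{-q\sum r_\omega}.
\]
\end{lem}

\begin{proof}
By symmetry let $\sigma=(s,+)$. Only intervals $U_j\subset(0,1]$ matter. Give each neutral observation with $X_{is}\in U_j$ the sign $\xi_i=1$ or $-1$ according to whether it lies in the left or the right half of $U_j$. Describe $X_{is}$ by $j$, this sign and its position within that half. Given all the other information, the signs are independent and symmetric. Let $\mathcal G_j$ be generated by all the data and labels except the signs belonging to $U_{j'}$, $j'\geq j$.

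Fix a window $\omega=[j_0,j_1]$ with $r_\omega\geq1$. Call an admissible cut \emph{permitted} unless it has direction $s$ and its gap meets $x_s+(0,2^{1-j_0}]$. The auxiliary path of $x$ is produced by Algorithm \ref{alg} with permitted cuts only, and ends when there is none. Changing the hidden signs affects neither the permitted cuts nor their indicators. Hence this path is $\mathcal G_{j_0}$-measurable.

An auxiliary test is a pair $(A,j)$, with $A$ on the auxiliary path and $j\in\omega$, such that \eqref{test} holds, its box $F$ satisfies \eqref{counts}, and every permitted cut of $A$ has indicator at most $\Lambda$. If there is a separated family of $r_\omega$ auxiliary tests, select by a fixed rule one whose last node comes as early as possible. The selection is $\mathcal G_{j_0}$-measurable. Let $D_\omega$ be the event that the family exists and that each of its tests satisfies
\begin{equation}\label{pass}
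\Big|\sum_{X_i\in A,\ X_{is}\leq z_j}(Y_i-\bar Y_A)\Big|\leq\Lambda\sqrt{10\kappa v(F)},
\end{equation}
where $z_j$ is the midpoint of $U_j$. Given $\mathcal G_{j_0}$, this inequality depends only on the signs in $F$. Thus $D_\omega\in\mathcal G_{j_1+1}$.

We claim that $\mathcal E\cap\{G_\sigma(\omega)\geq r_\omega\}\subset D_\omega$. Let $A^*$ be the last node of a separated family of $r_\omega$ true tests. If an ancestor of $A^*$ had been split by a cut that is not permitted, its gap would contain $[x_s-a_{-\sigma}(A^*),x_s]$ or $x_s+[2^{1-j_0},2^{2-j_0}]$. This contradicts \eqref{counts} and \eqref{test}. So the two paths agree down to $A^*$, the true tests are auxiliary tests, and every selected node $A$ contains $A^*$. If $A\neq A^*$, the marked cut of $A$ is permitted. Hence $\eta(A)\leq\Lambda$ for all selected nodes. By \eqref{counts} and \eqref{test}, the cut of $A$ that separates the observations at $z_j$ is admissible and has at most $10\kappa v(F)$ observations on its left. By the maximum strategy its indicator is at most $\Lambda$, and \eqref{ind} gives \eqref{pass}.

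It remains to bound $\PP(D_\omega|\mathcal G_{j_0})$. Reveal the signs box by box, in order of increasing volume. Outside the preceding boxes, $F$ contains at least
\[
v(F)/\kappa-2\kappa v(F)/H\geq v(F)/(2\kappa)
\]
observations of each of the two kinds counted by $N^\pm$. For one of these kinds, $|Y_i-\bar Y_A|\geq b:=(y_+-y_-)/2$. Conditionally on all other signs, the sum in \eqref{pass} is therefore $z+\frac12\sum_{i\leq M}b_i\xi_i$, with $z$ fixed, $|b_i|\geq b$ and $M\geq v(F)/(2\kappa)$. For $t>0$,
\[
\PP\Big(\big|z+\tfrac12\textstyle\sum b_i\xi_i\big|>t\Big)\geq\tfrac12\PP\Big(\big|\textstyle\sum b_i\xi_i\big|>2t\Big)\geq\tfrac14\PP\Big(b\big|\textstyle\sum\xi_i\big|>2t\Big).
\]
The first inequality is symmetry and the second is the contraction principle \cite[Theorem 4.4]{lt}. Take for $t$ the right side of \eqref{pass}. Since $M\geq cL^2$, the central limit theorem bounds the last expression below by $1-2^{-q}$ for some $q>0$. Thus $\PP(D_\omega|\mathcal G_{j_0})\leq2^{-qr_\omega}$. The windows are disjoint, so successive conditioning finishes the proof.
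\end{proof}

The windows may also be chosen after the data have been seen, provided that there are not too many of them.

\begin{thm}\label{thm_test}
For every $\Lambda\geq1$ and $\varepsilon>0$ there is $\delta>0$ such that, for each $x$, the following holds with high probability. For every face $\sigma$ and every family of at most $\delta L$ disjoint windows, $\sum_\omega G_\sigma(\omega)<\varepsilon L$.
\end{thm}

\begin{proof}
If the conclusion fails, we can choose integers $0\leq r_\omega\leq G_\sigma(\omega)$ with sum $\lceil\varepsilon L\rceil$. The number of choices of the windows and these integers is at most
\[
\sum_{M\leq\delta L}\binom{\lceil L\rceil}{M}^2\binom{\lceil\varepsilon L\rceil+M}{M}\leq2^{q\varepsilon L/2}
\]
for small $\delta$. Now apply Lemma \ref{lem_test} and a union bound.
\end{proof}

\section{Convergence}

We fix $0\leq\gamma<\beta<1$, put $V=n^\beta$ and assume $k\leq\lceil n^\gamma\rceil$. Section 5.1 provides the bounds on the marked indicator. The rate is proved in section 5.2 and extended to pruned trees in section 5.3.

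\subsection{Preliminaries}

We call a box $B$ \emph{$s$-thin} if $v(B)h_s(B)^{\alpha/2}\leq1$. Thin boxes take the place of the region of vanishing mesh size in \cite{xz}. For $x\in\Omega$ and $\bj\in\mathbb N_0^d$, define the reference box
\[
B_\bj=x+\prod_{s=1}^d(-2^{-j_s},2^{-j_s}].
\]
Let $\mathcal J_s$ be the set of $\bj$ for which $B_\bj$ is $s$-thin and $v(B_\bj)\geq V$. This set does not depend on $x$, and its elements have components at most $L+d$.

Put $g=(p,mp)$, and let $g^{\bj,s}$ be the average of $g$ in the variable $s$ over the $s$-th side of $B_\bj$. We call $x$ \emph{ordinary} if $n\int_{B_\bj}|g-g^{\bj,s}|\leq1$ for all $s$ and all $\bj\in\mathcal J_s$. The fluctuations of the sample are measured by
\[
W(B)=\sum_{X_i\in B}(1,Y_i)-n\int_Bg.
\]

\begin{lem}\label{lem_ord}
The points that are not ordinary have measure at most $CL^d/V$. If $x$ is ordinary and $\bj\in\mathcal J_s$, there are numbers $\mu(Q)$ such that
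\[
\sqrt{N(B)}\,|\bar Y_B-\mu(Q_s(B))|\leq C\lambda^2
\]
for every $\lambda\geq1$ and every box $B\subset B_\bj\cap\Omega$ with $N(B)\geq1$ and $|W(B)|\leq\lambda\sqrt{1+v(B)}$.
\end{lem}

\begin{proof}
Let $h=h_s(B_\bj)$. On $B_\bj$ we have
\[
|g(y)-g^{\bj,s}(y)|\leq\frac1h\int_{-h}^h|g(y+te_s)-g(y)|\,dt.
\]
By (A3) and Fubini's theorem, the integral over $x$ of $n\int_{B_\bj}|g-g^{\bj,s}|$ is at most $Cv(B_\bj)h^\alpha\leq C/V$. Markov's inequality and a union bound give the first claim.

Let $\mu(Q)\in[-K,K]$ be the ratio of the integrals over $Q$ of the second and first components of $g^{\bj,s}$. If $Q_s(B)=Q$, then $|n\int_B(m-\mu(Q))p|\leq C$, because $x$ is ordinary. Hence $N(B)|\bar Y_B-\mu(Q)|\leq C\lambda\sqrt{1+v(B)}$. Moreover $N(B)\geq v(B)/K-\lambda\sqrt{1+v(B)}$, which implies $\sqrt{1+v(B)}\leq C\lambda\sqrt{N(B)}$.
\end{proof}

For $\sigma=(s,\pm)$ and $\bj\in\mathcal J_s$, let the \emph{zone} $Z$ be the open interval of points on the side $\sigma$ of $x_s$ at a distance between $2^{-j_s}/(2H)$ and $2^{-j_s}/H$. We call $(\bj,\sigma)$ \emph{$\lambda$-regular} if there is a \emph{slow point} $t\in Z$ such that all boxes $B\subset B_\bj$ satisfy
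\begin{align}
|W(B)|&\leq\lambda\sqrt{v(B_\bj)},\label{reg1}\\
|W(B)|&\leq\lambda\sqrt{1+n|Q_s(B_\bj)|h_s(B)}\quad\text{if the $s$-th side of $B$ contains }t.\label{reg2}
\end{align}
An \emph{$s$-chain} is a componentwise nondecreasing sequence in $\mathcal J_s$ whose $s$-th component increases strictly.

\begin{lem}\label{lem_slow}
For every $\varepsilon>0$ there is $\lambda\geq1$ such that, for each $x$, the following holds with high probability. For every $\sigma=(s,\pm)$, every $s$-chain has fewer than $\varepsilon L$ members $\bj$ for which $(\bj,\sigma)$ is not $\lambda$-regular.
\end{lem}

\begin{proof}
There are at most $C^L$ chains. So it suffices to show that all members of a given chain of length $r=\lceil\varepsilon L\rceil$ are irregular with probability at most $(Ce^{-c\lambda})^r$, for large $\lambda$.

This event depends only on the observations in the first box, whose probability $\pi_0$ is at most $1/2$ because the box is thin and $v\geq V$. Compare the sample with a Poisson sample of mean size $n$. On configurations with $l$ points in that box, the likelihood ratio of the two restrictions is
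\[
\PP\big(\mathrm{Poi}(n-n\pi_0)=n-l\big)\big/\PP\big(\mathrm{Poi}(n)=n\big)\leq C.
\]
We may therefore work with the Poisson sample, for which disjoint regions are independent.

For a Borel set $D$ let $W^*(D)=\sup_B|W(B\cap D)|$. If $M(y)$ is a component of $W((-\infty,y]\cap D)$, $y\in\mathbb R^d$, Cairoli's inequality \cite{khosh} states that $\E\sup_y\varphi(M(y))^2\leq4^d\E\varphi(M(\infty))^2$ for nonnegative convex $\varphi$. By (A1), $\E e^{\pm\tau M(\infty)}\leq e^{C\tau^2n|D|}$ for $0\leq\tau\leq1/2$. The value on a box is an alternating sum of $2^d$ values of $M$. Hence, for a small constant $\theta>0$,
\begin{equation}\label{expmom}
\E\exp\big(\theta W^*(D)/\sqrt u\big)\leq C\qquad\text{if }u\geq\max\{1,n|D|\}.
\end{equation}

Put $\lambda'=\lambda/\sqrt{20H}$. Call an interval $I\subset Z$ good if $D=Q_s(B_\bj)\times I$ satisfies $W^*(D)\leq\lambda'\sqrt{1+n|D|}$. The children of $I$ are its second and fourth fifths, taken closed. Consider the conditions
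\begin{itemize}
\item[(a)] $W^*(B_\bj)\leq\lambda'\sqrt{v(B_\bj)}$;
\item[(b)] there is an infinite line of descent $Z=I_0\supset I_1\supset\cdots$ of good intervals.
\end{itemize}
Together they imply regularity, with $t$ the common point of the $I_l$. Indeed, let $I\ni t$ be the side of $B$. If $I\not\subset Z$, then $|I|\geq|Z|/5=h_s(B_\bj)/(20H)$, and (a) gives \eqref{reg2}. Otherwise let $I_l$ be the last interval containing $I$. Since $t\in I_{l+2}$, we have $|I|\geq|I_l|/25$, and the goodness of $I_l$ gives \eqref{reg2}.

By \eqref{expmom}, an interval is bad with probability at most $\pi=Ce^{-c\lambda}\leq1/4$. Let $\pi_l$, $l\geq1$, be the supremum over starting intervals of the probability that no good line of length $l$ starts there. Then $\pi_1\leq\pi$ and $\pi_{l+1}\leq\pi+\pi_l^2$, so $\pi_l\leq2\pi$. By K\"onig's lemma, (b) fails with probability at most $2\pi$. These failures are independent along a chain, since the zones are disjoint.

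For (a), let $B^1\supset\dots\supset B^{r'}$ be the boxes of a subchain, and put $B^{r'+1}=\emptyset$. The variables $\zeta_l=W^*(B^l\setminus B^{l+1})/\sqrt{v(B^l)}$ are independent. The volumes at least halve at each step, so
\[
\sum_lW^*(B^l)/\sqrt{v(B^l)}\leq4\sum_l\zeta_l.
\]
By \eqref{expmom}, condition (a) fails on the whole subchain with probability at most $(Ce^{-c\lambda})^{r'}$. If all $r$ members are irregular, then (a) or (b) fails for at least half of them. Summing over the $2^r$ subchains gives the required bound.
\end{proof}

Next we group the nodes by volume. Let $C_0=(4H)^d$. The root is the \emph{top} of generation zero. The \emph{stage} of a top $T$ consists of the nodes $A\subset T$ with $|A|>|T|/C_0$. Their children outside the stage are tops of the next generation. Tops of one generation are disjoint.

Define $\bj(T)$ by $2^{-j_s(T)-1}<h_s(T)\leq2^{-j_s(T)}$, so that $T\subset B_{\bj(T)}$ when $x\in T$. Let $\bj(T;s,j)$ be obtained from $\bj(T)$ by replacing the $s$-th component with $j$. Let $j^*=j^*(T,s)$ be the least $j\geq j_s(T)$ for which the corresponding reference box is $s$-thin, and put $w=w(T,s)=2^{-j^*}$.

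Let $A$ belong to the stage of $T$, let $\sigma=(s,\pm)$, and let $\ell\geq1$ be an integer. The points of $A$ within $2^{-\ell}w$ of the face $\sigma$ form an \emph{end slab of depth $\ell$}. Its \emph{range} is the interval $(j^*,j^*+\ell/2]$. Its \emph{pattern} is the set of integers $r\in[1,\ell/2]$ such that, for some node $A'$ with $A\subset A'\subset T$, the distance between the $\sigma$-faces of $A$ and $A'$ lies in $[2^{-r}w,2^{1-r}w)$. The slab is \emph{isolated} if its pattern has fewer than $\ell/100$ elements.

Isolated slabs are rare for a deterministic reason, of the kind familiar from mean porous sets \cite{kr}.

\begin{lem}\label{lem_iso}
The isolated end slabs of depth $\ell$ in the stage of $T$ cover a volume of at most $C2^{-\ell/3}|T|$.
\end{lem}

\begin{proof}
The stage is a union of at most $C_0$ nested sequences starting at $T$. Fix one of them, a face and a pattern $P$, and consider the positions of the faces of the corresponding slabs. If two positions have a distance in $[2^{-r}w,2^{1-r}w)$ with $1\leq r\leq\ell/2$, then $r\in P$.

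Divide the positions into at most $Ch_s(T)/w$ groups of diameter less than $w$. If $r\notin P$, a group of diameter less than $2^{1-r}w$ has diameter less than $2^{-r}w$. If $r\in P$, it splits into two such groups. We end with at most $C2^{\ell/100}h_s(T)/w$ groups of diameter less than $2^{1-\ell/2}w$. Their slabs cover at most $C2^{\ell/100-\ell/2}|T|$. Finally, there are at most $2^{\ell/10}$ patterns with fewer than $\ell/100$ elements.
\end{proof}

A face that is not isolated has passed many slow points, and this brings the maximum strategy into play.

\begin{lem}\label{lem_slab}
For every $\varepsilon>0$ there is $\ell_*$ such that, for each ordinary $x$, the following holds with high probability. Consider any family of non-isolated end slabs $S\ni x$ from different stages, with $v(S)\geq V$ and depths at least $\ell_*$. Suppose that, of any two with the same direction, the later one has its range entirely above that of the earlier one. Then the sum of their depths is at most $\varepsilon L$.
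\end{lem}

\begin{proof}
We work on $\mathcal E$ and take $\lambda$ from Lemma \ref{lem_slow} with $\varepsilon/(800d)$. Consider one slab, with data $T,A,\sigma,\ell$, where $\ell$ is large. At least $\ell/200$ elements $r$ of its pattern exceed $\ell/200$. To each of them assign
\[
j=j^*+r-\log_2H,\qquad\bj=\bj(T;s,j)\in\mathcal J_s.
\]
These $j$ lie in the range of the slab, so the indices from all slabs with a given face form an $s$-chain. By Lemma \ref{lem_slow}, the slabs whose indices are all irregular have total depth at most $\varepsilon L/2$.

Suppose now that one index $\bj$ of the slab is regular. Its slow point $t$ has distance between $2^{-r-1}w$ and $2^{-r}w$ from $x_s$. It lies in the $s$-th side of the node that puts $r$ into the pattern, but not in that of $A$. Let $A'$ be the last node on the path whose side contains $t$. Then
\[
2^{-\ell}w\leq a_\sigma(A')<2^{2-r}w=4\cdot2^{-j}/H.
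\]
The marked cut of $A'$ removes a child $D$ at the face $\sigma$, whose side contains $t$ and has length at most $a_\sigma(A')$. Let $M\supset D$ be the part of $A'$ within $2^{-j}$ of that face. Since $h_s(A')\geq w/(2C_0)$ and $\ell$ is large, $M$ fills at most half of $A'$. By \eqref{counts} and the choice of $H$, we have $N(M)\geq4N(D)$, and an admissible cut separates the observations in $M$ from the others.

The marked cut has an indicator at least as large as this one. By \eqref{ind},
\[
\sqrt{N(M)}\,|\bar Y_M-\bar Y_{A'}|\leq\sqrt{N(D)}\,|\bar Y_D-\bar Y_{A'}|.
\]
It follows that $|\bar Y_D-\bar Y_{A'}|\leq2|\bar Y_D-\bar Y_M|$. Both $D$ and $M$ lie in $B_\bj$, their sides contain $t$, and their common cross-section has measure at least $c|Q_s(B_\bj)|$. Hence \eqref{reg2} and Lemma \ref{lem_ord} give
\[
\eta(A')\leq C\sqrt{N(D)}\,|\bar Y_D-\bar Y_M|\leq C\lambda^2=:\Lambda,
\]
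where $\Lambda$ does not depend on $\ell_*$.

Now take the face $-\sigma$ and the window
\[
\omega=\big[j^*+\log_2(16C_0),\ j^*+\lfloor\ell/200\rfloor\big].
\]
Since $a_{-\sigma}(A')\geq w/(4C_0)$ and $V\geq kL^2$, every pair $(A',j')$ with $j'\in\omega$ is a test. Thus $G_{-\sigma}(\omega)\geq\ell/(400\log_2H)$. For a given face these windows lie in disjoint ranges within $[0,L]$, so there are at most $3L/\ell_*$ of them. Apply Theorem \ref{thm_test} with $\varepsilon/(1600d\log_2H)$ and take $\ell_*\geq3/\delta$. The remaining slabs then also have total depth at most $\varepsilon L/2$.
\end{proof}

\subsection{Main results}

We now let $x$ be uniform on $\Omega$ and independent of the sample, and we assume
\[
\beta<\gamma_0:=(1+2d^2/\alpha)^{-d}.
\]
Let $T_0\supset T_1\supset\cdots$ be the tops on the path of $x$. On $\mathcal E$ there is a first index $i_*\leq L$ with $v(T_{i_*})<V$. We truncate the last stage as follows. Take the first node on the path with $v<V$, enlarge it within its parent until $v=V$, and denote the result again by $T_{i_*}$.

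For each $i<i_*$, the box $T_{i+1}$ is cut off, in some direction $s$, from a node in the stage of $T_i$. We define the \emph{jump} of this stage by
\[
\ell_i=\max\big\{0,\lfloor\log_2(w(T_i,s)/h_s(T_{i+1}))\rfloor\big\}.
\]

\begin{lem}\label{lem_jump}
For every $\varepsilon>0$ and every sufficiently large $\ell_*$, with high probability
\[
\sum_{i<i_*}\ell_i\,1_{\{\ell_i\geq\ell_*\}}\leq\varepsilon L.
\]
\end{lem}

\begin{proof}
If $\ell_i\geq\ell_*$, then $T_{i+1}$ lies in an end slab of depth $\ell_i$ with $v\geq V$. Every later top $T$ has $j^*(T,s)\geq j^*(T_i,s)+\ell_i$, so the ranges are ordered as in Lemma \ref{lem_slab}. By Lemmas \ref{lem_ord} and \ref{lem_slab}, the non-isolated slabs contribute at most $\varepsilon L/2$ with high probability.

Let $\ell_i'=\ell_i$ if $i<i_*$, $\ell_i\geq\ell_*$ and the slab is isolated, and let $\ell_i'=0$ otherwise. Fix a sample in $\mathcal E$. Given a top $T_i$ with $i<i_*$, the earlier $\ell'$ are determined and $x$ is uniform on $T_i$. Lemma \ref{lem_iso} gives $\E[2^{\ell_i'/4}|T_i]\leq1+C2^{-\ell_*/12}$. Therefore, for large $\ell_*$,
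\[
\PP\Big(\sum\ell_i'>\varepsilon L/2\Big)\leq2^{-\varepsilon L/8}\big(1+C2^{-\ell_*/12}\big)^L\leq n^{-\varepsilon/16}.\qedhere
\]
\end{proof}

Let $s_i$ be a direction that maximizes $h_s(T_i)/h_s(T_{i+1})$, and let $\rho_i$ be this maximum. We call stage $i$ \emph{thin} if $B_{\bj(T_i)}$ is $s_i$-thin, and \emph{thick} otherwise.

\begin{lem}\label{lem_count}
There are constants $c_1,C_1>0$ such that, with high probability, at least $c_1L$ stages $i<i_*-1$ are thin and satisfy $4H\leq\rho_i\leq C_1$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem_jump} with $\varepsilon=(\gamma_0-\beta)/(10d)$ and $\ell_*\geq\log_2C_0$. In particular every jump is at most $\varepsilon L$. Put $u_i=\log_2v(T_i)$ and $b_s(i)=-\log_2h_s(T_i)$. The \emph{drop} $u_i-u_{i+1}$ is at most $d\log_2\rho_i$. Only the direction of the last cut of a stage can shrink by a factor of $C_0$ or more. So all directions other than $s_i$ shrink by at most $C_0$.

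Consider a thick stage and put $s=s_i$. Then $j^*>j_s(T_i)$, and the minimality of $j^*$ gives
\[
\log_2(n|Q_s(T_i)|)\geq(1+\alpha/2)j^*-C.
\]
Moreover $b_s(i+1)\leq j^*+\ell_i+C$ and $u_{i+1}\geq\log_2(n|Q_s(T_i)|)-b_s(i+1)-C$. Together these give
\begin{equation}\label{thick}
b_s(e)\leq\frac2\alpha(u_e+3\varepsilon L)
\end{equation}
for $e=i+1$, and by monotonicity for all $e\leq i+1$.

For each direction $s$ take the last thick stage $i$ with $s_i=s$, if there is one. Let $e_1<\dots<e_r$, $r\leq d$, be the resulting values of $i+1$, and put $e_0=0$. The directions of all thick stages $i\in[e_{l-1},e_l)$ satisfy \eqref{thick} at $e=e_l$. These stages therefore have total drop at most $(2d^2/\alpha)(u_{e_l}+3\varepsilon L)$. If $\Theta_l$ is the total drop of the thin stages in the same interval, we obtain
\[
u_{e_{l-1}}+3\varepsilon L\leq(1+2d^2/\alpha)(u_{e_l}+3\varepsilon L)+\Theta_l.
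\]
All stages $i\geq e_r$ are thin, $u_0=L$ and $u_{i_*}=\beta L$. Iteration shows that the thin stages have total drop at least $(\gamma_0-\beta-3\varepsilon)L$.

In a thin stage $w(T_i,s_i)\geq h_{s_i}(T_i)$, so $\rho_i\leq C_02^{\ell_i}$. The thin stages with $\ell_i\geq\ell_*$ thus have total drop at most $2d\varepsilon L$. The other thin stages have total drop at least $(\gamma_0-\beta)L/2$, and each has $\rho_i\leq C_02^{\ell_*}$. Hence there are at least $cL$ of them. Finally, $\rho_i\geq C_0^{1/d}=4H$ in every stage but the last.
\end{proof}

We can now prove that the cells shrink algebraically.

\begin{thm}\label{thm_diam}
Assume (A1)--(A3), and let $0\leq\gamma<\beta<\gamma_0$ and $k\leq\lceil n^\gamma\rceil$. Let $X$ be independent of the sample. With probability at least $1-Cn^{-c}$, the path of $X$ contains a node $A$ with $v(A)\geq n^\beta$ and $\operatorname{diam}A\leq Cn^{-c}$.
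\end{thm}

\begin{proof}
Since $p\leq K$, we may replace $X$ by the uniform point $x$. With high probability $x$ is ordinary and
\begin{equation}\label{central}
n|Q_s(T_i)|\,a_\sigma(T_i)\geq kL^2\qquad\text{for all }i<i_*\text{ and all }\sigma=(s,\pm).
\end{equation}
Indeed, \eqref{central} excludes at most a fraction $2dkL^2/V$ of each top, and there are at most $L$ generations.

For each stage in Lemma \ref{lem_count}, let $\sigma$ be the face of $T_i$ in direction $s=s_i$ that is farther from $x$, and let $\bj=\bj(T_i)$. The indices with a given face form an $s$-chain. By Lemma \ref{lem_slow} with $\varepsilon=c_1/(4d)$, at least $c_1L/2$ of the pairs $(\bj,\sigma)$ are $\lambda$-regular, for a constant $\lambda$.

In such a stage $a_\sigma(T_i)>2^{-j_s}/4$ and $a_\sigma(T_{i+1})\leq2^{-j_s}/(4H)$. So the marked cut of some node $A$ of the stage separates the slow point from $x_s$. The discarded child satisfies \eqref{reg2}. The other child contains $T_{i+1}$, so its volume is at least $c|B_\bj|$, and it satisfies \eqref{reg1}. Thus both children have $|W|\leq C\lambda\sqrt{1+v}$. They have the same cross-section, so Lemma \ref{lem_ord} and \eqref{ind} give $\eta(A)\leq\Lambda$ for a constant $\Lambda$.

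Keep every third of these nodes. At least $c_1L/6$ remain, their volumes differ by factors of at least $C_0^2$, and each contains a top satisfying \eqref{central}.

Now fix an arbitrary direction $s$. For each remaining node $A$, let $\sigma$ be its farther face in this direction, and define $j$ by $2^{2-j}\leq a_\sigma(A)<2^{3-j}$. Then $(A,j)$ is a test for the window $[j,j]$, and its box has volume between $|A|/16$ and $|A|/4$. These tests are therefore separated. One of the two faces accounts for at least $c_1L/12$ of them. By Theorem \ref{thm_test}, with high probability they involve more than $\delta L$ different values of $j$. Hence the last of the nodes has $h_s\leq16n^{-\delta}$. This holds for every $s$.
\end{proof}

The first rate concerns trees stopped at a minimal leaf size.

\begin{thm}\label{thm_leaf}
Assume (A1)--(A3), and let $k=\lceil n^\gamma\rceil$ with $0<\gamma<\gamma_0$. Then the estimator produced by Algorithm \ref{alg} satisfies \eqref{rate}, with $c$ and $C$ depending only on $d,\alpha,K,\nu$ and $\gamma$.
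\end{thm}

\begin{proof}
For $0<h<1$, let $\tilde m$ be a mollification of $m$ at scale $\sqrt h$. Then $\|m-\tilde m\|_{L^2}^2\leq Ch^{\alpha/2}$, and $\tilde m$ varies by at most $C\sqrt h$ on a box of diameter at most $h$. Since $\mu_B$ is the best constant approximation of $m$ in $L^2(B,p\,dx)$, \eqref{means} shows that on $\mathcal E$ every subtree satisfies
\begin{equation}\label{approx}
\int(\hat m_{\mathcal S}-m)^2p\leq C\Big(h^{\alpha/2}+\sum_{B\in\mathcal S,\ \operatorname{diam}B>h}|B|+\frac{L^3\#\mathcal S}{n}\Big).
\end{equation}
Here $\#\mathcal S\leq n^{1-\gamma}$. Take $\beta=(\gamma+\gamma_0)/2$, and let $h=Cn^{-c}$ be the bound of Theorem \ref{thm_diam}. The middle term then has expectation at most $Cn^{-c}$.

Outside $\mathcal E$ we use $|\hat m_{\mathcal S}|\leq\max_i|Y_i|$ and $\E\max_i|Y_i|^4\leq CL^4$. By the Cauchy--Schwarz inequality, this event contributes at most $CL^2/\sqrt n$.
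\end{proof}

\subsection{Extension to pruned trees}

The procedure recommended in \cite{bfos} grows a large tree and then prunes it. Let $k=1$, and let $\hat{\mathcal S}$ minimize
\[
\sum_{i=1}^n\big(Y_i-\hat m_{\mathcal S}(X_i)\big)^2+L^4\,\#\mathcal S
\]
over all subtrees. No knowledge of $\alpha$ is needed. The new difficulty is that end cuts might produce too many small leaves before the cells have shrunk.

\begin{thm}\label{thm_prune}
Under (A1)--(A3), the pruned estimator $\hat m_{\hat{\mathcal S}}$ satisfies \eqref{rate}, with $c$ and $C$ depending only on $d,\alpha,K$ and $\nu$.
\end{thm}

\begin{proof}
As before, it suffices to work on $\mathcal E$. Put $\beta_0=\gamma_0/2$, and let $\mathcal S_0$ be the subtree in which exactly the nodes with $v\geq n^{\beta_0}$ are split. The minimality of $\hat{\mathcal S}$ and \eqref{risks} give
\[
\sum_{B\in\hat{\mathcal S}}R(B)\leq3\sum_{B\in\mathcal S_0}R(B)+CL^4\#\mathcal S_0.
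\]
In view of \eqref{approx} and Theorem \ref{thm_diam}, it remains to prove $\E[1_{\mathcal E}\#\mathcal S_0]\leq Cn^{1-c}$.

We apply section 5.1 with $\gamma=0$, $\beta=\alpha\beta_0/8$ and $V=n^\beta$. At most $n/V$ leaves have $v>V$. Consider any other leaf, cut in direction $s$ from a parent $A$ in the stage of $T$. It lies in a slab $S$ at a face of $A$ with $V\leq v(S)<2V$ and dyadic width $2^{-J}$. For $j=J-\lceil\beta L\rceil$ we have
\[
2^{-j}\leq4V^2n^{-\beta_0}h_s(A),\qquad v(B_{\bj(T;s,j)})\leq CV^2.
\]
Hence $j\geq j_s(T)$, and this reference box is $s$-thin because $V^3n^{-\alpha\beta_0/2}=1/V$. So $j^*\leq j$, and $S$ is an end slab of depth at least $\beta L$.

Let $\Sigma$ be the union of these slabs. By Lemma \ref{lem_iso}, summed over generations and depths, the isolated ones cover at most $CLn^{-\beta/3}$. By Lemma \ref{lem_slab} with $\varepsilon=\beta/2$, an ordinary point lies in a non-isolated one with probability at most $Cn^{-c}$. Lemma \ref{lem_ord} and Fubini's theorem give $\E[1_{\mathcal E}|\Sigma|]\leq Cn^{-c}$.

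Each slab contains a dyadic box $D$ with sides at least a quarter as long, and it lies in the sevenfold dilate of $D$. By \eqref{counts}, this dilate holds at most $Cv(D)$ observations. There are at most $CL^d$ shapes of such $D$, and distinct dyadic boxes of one shape are disjoint. Thus $\Sigma$ holds at most $CL^dn|\Sigma|$ observations. Every leaf holds at least one, so $\#\mathcal S_0\leq n/V+CL^dn|\Sigma|$.
\end{proof}

\begin{rem}
By Jensen's inequality, an average of such trees, each grown on a subsample of size $n'$ drawn without replacement, has risk at most $C(n')^{-c}$. For binary responses \eqref{ind} is the Gini criterion, so the excess misclassification risk also decays algebraically.
\end{rem}

For Lipschitz functions the minimax rate is $n^{-2/(d+2)}$, and a regular histogram attains it \cite{gkkw}. Our last result shows that CART cannot match this exponent in general, however it is pruned.

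\begin{thm}\label{thm_lower}
Let $d\geq7$ and $r=\lfloor d/2\rfloor+1$. Let $X$ be uniform, the noise independent standard Gaussian, and
\[
m(x)=\phi(x)+\sum_{s>r}x_s,\qquad\phi(x)=\prod_{s\leq r}\big(x_s-\tfrac12\big).
\]
With probability at least $1-2/n$, every subtree $\mathcal S$ of the tree grown with $k=1$ satisfies
\[
\int_\Omega(\hat m_{\mathcal S}-m)^2\geq cL^{-3}n^{-4/(r(d+2-r))},
\qquad\text{where }\frac4{r(d+2-r)}<\frac2{d+2}.
\]
\end{thm}

\begin{proof}
On $\mathcal E$, replacing the sample means of the children in \eqref{ind} by $\mu_{A'}$ and $\mu_{A''}$ changes the indicator by at most $CL^{3/2}$. Consider a node $A$ whose first $r$ sides are uncut. A cut in a direction $s\leq r$ has $\mu_{A'}=\mu_{A''}$, so its indicator is at most $CL^{3/2}$. The longest of the other sides has length $h\geq|A|^{1/(d-r)}$. If $v(A)\geq2L^2$, halving it gives an indicator of at least $ch\sqrt{v(A)}-CL^{3/2}$. Hence no direction $s\leq r$ is cut while
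\[
v(A)\geq v_0:=CL^3n^{2/(d+2-r)}.
\]
So in every node either the first $r$ sides are uncut, or the other side lengths have product at most $v_0/n$.

There are at most $n$ leaves, so those with $|B|\geq1/(2n)$ cover at least half of $\Omega$. Each of them has a side $s\leq r$ with $h_s(B)\geq(2v_0)^{-1/r}$. The function $m$ is affine in $x_s$, with a slope of modulus at least $|\phi|$. Therefore
\[
\int_B(m-\bar Y_B)^2\geq\frac{h_s(B)^2}{12}\int_B\phi^2.
\]
The integral of $\phi^2$ over any subset of $\Omega$ of measure at least $1/2$ is at least $c$. Summing over these leaves completes the proof.
\end{proof}

\section*{Concluding remarks}

We have shown that the unmodified CART rule converges at an algebraic rate, uniformly over the distributions satisfying (A1)--(A3), under either a minimal leaf size or cost-complexity pruning. As in the theory of adaptive finite elements, the maximum strategy carries a bound on the marked indicator over to the part that has not been refined. Here the noise makes that bound unlikely to persist, and so it forces refinement in every direction.

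The exponent produced by the proof is very small, and we have not determined the best one. Theorem \ref{thm_lower} shows that it is at most of order $d^{-2}$. Our argument also needs all directions to compete at every node, so it gives no rate for random forests that examine only a subset of the variables. The noiseless case is not covered either.

\begin{thebibliography}{99}

\bibitem{bdl} G. Biau, L. Devroye and G. Lugosi, \textit{Consistency of random forests and other averaging classifiers}, J. Mach. Learn. Res., 9 (2008), 2015--2033.

\bibitem{blum} R. Blum, M. Hiabu, E. Mammen and J. T. Meyer, \textit{Consistency of random forest type algorithms under a probabilistic impurity decrease condition}, arXiv:2309.01460.

\bibitem{bfos} L. Breiman, J. H. Friedman, R. A. Olshen and C. J. Stone, \textit{Classification and Regression Trees}, Wadsworth, Belmont, 1984.

\bibitem{ckt} M. D. Cattaneo, J. M. Klusowski and P. M. Tian, \textit{On the pointwise behavior of recursive partitioning and its implications for heterogeneous causal effect estimation}, arXiv:2211.10805.

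\bibitem{chi} C.-M. Chi, P. Vossler, Y. Fan and J. Lv, \textit{Asymptotic properties of high-dimensional random forests}, Ann. Statist., 50 (2022), 3415--3438.

\bibitem{gkkw} L. Gy\"orfi, M. Kohler, A. Krzy\.zak and H. Walk, \textit{A Distribution-Free Theory of Nonparametric Regression}, Springer, New York, 2002.

\bibitem{kahane} J.-P. Kahane, \textit{Some Random Series of Functions}, 2nd ed., Cambridge University Press, 1985.

\bibitem{khosh} D. Khoshnevisan, \textit{Multiparameter Processes}, Springer, New York, 2002.

\bibitem{kt} J. M. Klusowski and P. M. Tian, \textit{Large scale prediction with decision trees}, J. Amer. Statist. Assoc., 119 (2024), 525--537.

\bibitem{kr} P. Koskela and S. Rohde, \textit{Hausdorff dimension and mean porosity}, Math. Ann., 309 (1997), 593--609.

\bibitem{lt} M. Ledoux and M. Talagrand, \textit{Probability in Banach Spaces}, Springer, Berlin, 1991.

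\bibitem{mw} R. Mazumder and H. Wang, \textit{On the convergence of CART under sufficient impurity decrease condition}, Adv. Neural Inf. Process. Syst., 36 (2023).

\bibitem{msv} P. Morin, K. G. Siebert and A. Veeser, \textit{A basic convergence result for conforming adaptive finite elements}, Math. Models Methods Appl. Sci., 18 (2008), 707--737.

\bibitem{nummelin} E. Nummelin, \textit{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete, 43 (1978), 309--318.

\bibitem{sbv} E. Scornet, G. Biau and J.-P. Vert, \textit{Consistency of random forests}, Ann. Statist., 43 (2015), 1716--1741.

\bibitem{siebert} K. G. Siebert, \textit{A convergence proof for adaptive finite elements without lower bound}, IMA J. Numer. Anal., 31 (2011), 947--970.

\bibitem{wa} S. Wager and S. Athey, \textit{Estimation and inference of heterogeneous treatment effects using random forests}, J. Amer. Statist. Assoc., 113 (2018), 1228--1242.

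\bibitem{xz} Y. Xu and J. Zou, \textit{Convergence of an adaptive finite element method for distributed flux reconstruction}, Math. Comp., 84 (2015), 2645--2663.

\bibitem{zheng} Q.-C. Zheng, S.-H. Lyu, S.-Q. Zhang, Y. Jiang and Z.-H. Zhou, \textit{On the consistency rate of decision tree learning algorithms}, Proc. Mach. Learn. Res., 206 (2023).

\end{thebibliography}
\end{document}
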